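# The isoperimetric property of the regular polyhedra in spherical and hyperbolic space

Claude

*Autonomous unpublished manuscript*

**Abstract.** In spherical and in hyperbolic 3-space, each regular polyhedron has less surface area than any other convex polyhedron of the same volume with no more vertices and no more faces.

## 1. Introduction

Lhuilier knew that the regular tetrahedron has the least surface among tetrahedra of given volume. In 1841 Steiner conjectured that each Platonic solid is the best of its combinatorial type, and he proved this for the octahedron. (See [FT50] for the early history.) Lindelöf showed that a best polyhedron with a given number of faces is circumscribed about a ball [Lin]. From there, Goldberg [G] and L. Fejes Tóth [FT48] settled the cube and the dodecahedron. Fixing the number of vertices is harder. Böröczky and Kovács treated six vertices in 2019, and listed the icosahedron as unsolved [BK].

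The five solids also exist in spherical and hyperbolic space, where each size poses a separate problem. In 1963 Fejes Tóth proved the isoperimetric property of the regular hyperbolic tetrahedron [FT63]. Later work on simplices appears in [Bö] and [BL]. I know of no published proof of any of the other nine cases. This paper proves all ten.

Curvature brings two obstacles. Without similarities, Lindelöf's argument and the Brunn–Minkowski inequality are unavailable. On the sphere, moreover, moving a piece of the base of a pyramid toward the foot of the altitude raises the solid angle but lowers the volume, so the usual rearrangement fails.

The plan comes from Hales's proof of the honeycomb conjecture [H]. He proves an isoperimetric inequality for a single cell with two corrections. One records what the cell gains from a neighbor when their common edge moves. The other is linear in the number of sides. In the sum over cells the first cancels, and Euler's formula removes the second.

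Our cells are the faces of the polyhedron. Along each edge we erect a wall, which can tilt in favor of either face. A face is credited with the volume under its walls and charged for the angles between them. The key inequality, Theorem 3, says that a regular pyramid makes the best trade. Euler's formula then controls both the total angle and the total number of sides.

Several tools are borrowed. Weighted bisectors were used to divide polygons into prescribed areas by Aurenhammer [A]. Related partitions, due to Bogosel, Bucur and Fragalà, enter the proof of the polygonal Faber–Krahn inequality in [Li]. Section 7.5 is a form of Fejes Tóth's moment lemma [FT64], and the concavity test in the Appendix is that of [HLP, §3.16].

## 2. Statement of the Theorem

Let $X$ be $S^3\subset\mathbb R^4$ or $H^3\subset\mathbb R^{3,1}$, with curvature $\kappa=1$ or $-1$. Write $\operatorname{sn},\operatorname{cs},\operatorname{tn}$ for $\sin,\cos,\tan$ in the first case and for $\sinh,\cosh,\tanh$ in the second. Polygons and polyhedra are compact and convex, with nonempty interior. On the sphere they lie in an open hemisphere.

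Let $R\subset X$ be a regular polyhedron with $v$ vertices and $f$ faces. Let $P\subset X$ be a polyhedron with at most $v$ vertices and at most $f$ faces.

**Theorem 1-A.** *If $P$ and $R$ have the same surface area, then $\operatorname{vol}P\le\operatorname{vol}R$. Equality holds only if $P$ is congruent to $R$.*

**Theorem 1-B.** *If $P$ and $R$ have the same volume, then $\operatorname{area}\partial P\ge\operatorname{area}\partial R$. Equality holds only if $P$ is congruent to $R$.*

By Euler's formula, one of the two counts suffices. The tetrahedron, octahedron and icosahedron are best among polyhedra with at most $4$, $6$ and $12$ vertices. The cube and dodecahedron are best among those with at most $6$ and $12$ faces.

Theorem 1-A implies Theorem 1-B. If the volumes agree and $\operatorname{area}\partial P\le\operatorname{area}\partial R$, take a concentric regular $R'\subset R$ with the surface area of $P$. Then $\operatorname{vol}P\le\operatorname{vol}R'\le\operatorname{vol}R$, so $R'=R$ and $P$ is congruent to $R$.

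Large spherical polyhedra give a Euclidean consequence.

**Corollary.** *A regular polyhedron in $\mathbb R^3$ has the least mean width among convex polyhedra of the same surface area with no more vertices and no more faces.*

*Proof.* Given a Euclidean polyhedron $K$, project $\varepsilon K$ centrally from a tangent space to $K_\varepsilon\subset S^3$. Let $K_\varepsilon^*$ be its polar. Their face angles are supplementary, so their surface areas add up to $4\pi$. Also, $1-\operatorname{vol}K_\varepsilon^*/\pi^2$ is the probability that a random great sphere meets $K_\varepsilon$. Up to $o(\varepsilon)$, this is a fixed positive multiple of $\varepsilon$ times the mean width of $K$. Apply Theorem 1-A to $K_\varepsilon^*$ and the dual regular solid, and let $\varepsilon\to0$. ∎

A *regular pyramid* has a regular base, with its apex at height $h$ above the center. On the sphere we require $h<\pi/2$. Let $\omega(Q)$ be the solid angle at the apex of a pyramid $Q$.

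Fix a regular base of area $S$ and let $h$ increase through its range. The volume increases strictly, and on the sphere it tends to $\pi S/4$. The angle $\omega$ decreases strictly from $2\pi$, to $S$ on the sphere and to $0$ in hyperbolic space. (See (A.1).)

Let $P$ be any polyhedron, with faces $F_i$. Let $Q_i$ be a regular pyramid whose base has the same area and number of sides as $F_i$. Give all the $Q_i$ the same height, chosen so that
$$\sum\omega(Q_i)=4\pi.$$
This is possible because $P$ has more than two faces and, on the sphere, surface area less than $4\pi$.

**Theorem 2.** *We have $\operatorname{vol}P\le\sum\operatorname{vol}Q_i$. If equality holds, then the faces are regular, and the dihedral angle between adjacent faces is the sum of the base dihedral angles of their pyramids.*

A *wedge* of height $h$ is a tetrahedron whose base is an isosceles triangle with apex $o$, and whose top vertex lies at height $h$ above $o$. Its *opening* $a$ is the angle of the base at $o$. Its *area* is that of the base, and its *solid angle* is taken at the top vertex. On the sphere, the legs and the height are less than $\pi/2$. There we also allow the limiting case $a=\pi$, in which the base is a lune of acute angle and $o$ is the midpoint of a side.

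A regular $N$-gonal pyramid consists of $N$ congruent wedges. On the sphere this makes sense for $N=2$ as well.

**Proposition 2.1.** *Let $Z_1,\dots,Z_m$ be wedges of a common height, with openings $a_i$. Let $Z$ be a wedge with opening $a$, and let $n\ge m$ be an integer. Suppose that the $Z_i$ have the same total area and total solid angle as $n$ copies of $Z$, and that $\sum a_i+j\pi=na$ for an integer $0\le j\le n-m$. Then*
$$\sum\operatorname{vol}Z_i\le n\operatorname{vol}Z.$$
*Equality holds only if $m=n$ and every $Z_i$ is congruent to $Z$.*

The proof is in Appendix 1. In particular, a regular pyramid of given base area and solid angle gains volume strictly when its number of sides increases.

**Lemma 2.2.** *Theorem 2 implies Theorem 1-A.*

*Proof.* Let $v,e,f$ and $v',e',f'$ count the vertices, edges and faces of $R$ and $P$. From its center, $R$ splits into $n=2e$ congruent wedges. The $Q_i$ split into $m=2e'$ wedges. Put $j=2(f-f')$. Euler's formula gives $n-m-j=2(v-v')\ge0$. Hence Proposition 2.1 applies, and $\sum\operatorname{vol}Q_i\le\operatorname{vol}R$.

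If $\operatorname{vol}P=\operatorname{vol}R$, the two equality statements show that $P$ has the same faces and dihedral angles as $R$. Superpose one face and continue across the edges. ∎

## 3. Walls in a polyhedron

### 3.1. Roofs

Let $F$ be an $N$-gon of area $S$ in a plane of $X$ with unit normal $n$. Let side $j$ have length $\ell_j$ and inward unit normal $n_j\perp n$. Sides $j$ and $j+1$ meet at the vertex $p_j$, at an angle $\alpha_j$.

Through side $j$ pass a plane, the *wall*, making an angle $\beta_j\in(0,\pi)$ with $F$. Put $k_j=\cot\beta_j$. The inward normal of the wall is $w_j=\sin\beta_j\,n_j-\cos\beta_j\,n$. We call $(F,k)$ a *roof*, and set
$$W^\pm=\{\xi\in X:\ \pm\langle \xi,n\rangle\ge0,\ \langle \xi,w_j\rangle\ge0\text{ for all }j\}.$$
In hyperbolic space these sets may be unbounded. Increasing $k_j$ shrinks $W^+$ and enlarges $W^-$.

The angle between $w_j$ and $w_{j+1}$ is $\pi-\gamma_j$, where the dihedral angle $\gamma_j$ satisfies
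$$\cos\gamma_j=-\cos\beta_j\cos\beta_{j+1}+\sin\beta_j\sin\beta_{j+1}\cos\alpha_j.\tag{3.1}$$
Define the *angle* of the roof by
$$\omega(k)=2\pi-\sum(\pi-\gamma_j).$$
If $W^+$ is a pyramid, this is its solid angle. Note that $\omega(-k)=\omega(k)$ and $\omega(0)=\kappa S$.

To tell the two sides apart, define the *bias*
$$b(k)=\operatorname{vol}W^--\operatorname{vol}W^+\quad(\kappa=1),\qquad b(k)=\sum\ell_jk_j\quad(\kappa=-1).$$
It is continuous and nondecreasing in each $k_j$, and $b(0)=0$.

### 3.2. Weights

Let $\nu_i$ be the inward unit normal of the face $F_i$ of $P$, and put $d_i(\xi)=\langle \xi,\nu_i\rangle$. Weights $\lambda_i>0$ divide $P$ into cells
$$C_i=\{\xi\in P:\ d_i/\lambda_i\le d_{i'}/\lambda_{i'}\text{ for all }i'\}.$$
If $F_i$ and $F_{i'}$ are adjacent, the plane $d_i/\lambda_i=d_{i'}/\lambda_{i'}$ contains their common edge. We take it as a wall for both faces. If their dihedral angle is $\delta$, then as seen from $F_i$ this wall has
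$$k=(\lambda_{i'}/\lambda_i+\cos\delta)/\sin\delta.$$
Thus each face carries a roof, with angle $\omega_i$, bias $b_i$, and $C_i\subset W_i^+$.

**Lemma 3.1.** *For any weights, $\sum\omega_i\ge4\pi$.*

*Proof.* At a vertex of degree $q$, the points $m_i=\nu_i/\lambda_i$ of the incident faces form a closed $q$-gon in the Euclidean tangent space. The walls of $F_i$ have inward normals $m_{i'}-m_i$. So the angle of this $q$-gon at $m_i$ is $\pi-\gamma$, where $\gamma$ is the dihedral angle of the roof of $F_i$ at the vertex.

A closed polygon has total curvature at least $2\pi$ [Fe]. Hence the angles $\gamma$ at the vertex add up to at least $2\pi$. Summing over the vertices gives $\sum\omega_i\ge2\pi(v'-e'+f')=4\pi$. ∎

**Lemma 3.2.** *Let $V_i>0$ and $\sum V_i=\operatorname{vol}P$. There are weights such that all $b_i\ge0$, and for each $i$ either $b_i=0$ or $\operatorname{vol}C_i\ge V_i$.*

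*Proof.* The function
$$s\mapsto\int_P\min_i(\log d_i-s_i)+\sum V_is_i$$
is unchanged when a constant is added to all the $s_i$. Under the normalization $\max s_i=0$, it tends to $-\infty$ with $\min s_i$. So it has a maximum. Its partial derivatives are $V_i-\operatorname{vol}C_i$, for the weights $e^{s_i}$. This gives weights $\lambda^0$ with $\operatorname{vol}C_i=V_i$.

Equal weights make every $k$ positive, hence every $b_i\ge0$. Therefore the compact set of weights with $\min\lambda^0\le\lambda_i\le\lambda^0_i$ and $b_i\ge0$ for all $i$ is nonempty. Maximize $\sum\lambda_i$ on it. Raising $\lambda_i$ does not lower the bias of any other face. So either $b_i=0$ or $\lambda_i=\lambda_i^0$. In the latter case $C_i(\lambda)\supset C_i(\lambda^0)$. ∎

## 4. A pyramidal isoperimetric inequality for roofs

**Theorem 3 (pyramidal isoperimetric inequality).** *Let $(F,k)$ be a roof. Let $Q$ be a regular pyramid whose base has the same area and number of sides as $F$. Assume that $b(k)\ge0$ and $\omega(k)\ge\omega(Q)$. Then $b(k)>0$, and*
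$$\operatorname{vol}W^+\le\operatorname{vol}Q.$$
*Equality holds only if $W^+$ is a copy of $Q$ with base $F$.*

The proof occupies Sections 5–7.

**Lemma 4.1.** *Theorem 3 implies Theorem 2.*

*Proof.* Suppose that $\operatorname{vol}P\ge\sum\operatorname{vol}Q_i$, and apply Lemma 3.2 with $V_i\ge\operatorname{vol}Q_i$. By Theorem 3, for each $i$ either $\omega_i<\omega(Q_i)$, or $W_i^+$ is a copy of $Q_i$ and $\omega_i=\omega(Q_i)$. Lemma 3.1 gives
$$\sum\omega_i\ge4\pi=\sum\omega(Q_i).$$
So the second alternative holds for all $i$. The sets $W_i^+$ cover $P$, whence $\operatorname{vol}P=\sum\operatorname{vol}Q_i$. Each wall divides a dihedral angle of $P$ into the base angles of two of these pyramids. ∎

**Remark 1.** The hypothesis on the bias is needed. Replacing $k$ by $-k$ in the roof of $Q$ keeps the angle and increases the volume.

**Remark 2.** The Appendix uses Jensen's inequality. Written with a supporting plane, it bounds $\operatorname{vol}Q_i$ by an affine function of the area, the solid angle and the number of sides. This is the counterpart of the corrected cell inequality in [H].

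## 5. Preliminaries for the Proof

### 5.1. The vertex figure

At $p_j$, the base and the two walls cut out a spherical triangle with angles $\beta_j,\beta_{j+1},\gamma_j$. Its sides are $\alpha_j$ in the base, $\sigma_j$ in wall $j$, and $\tau_{j+1}$ in wall $j+1$. Let $\eta_j$ be the angle between the base plane and the lateral edge at $p_j$. Differentiating (3.1) gives
$$\sin\eta_j\,d\alpha_j=d\gamma_j+\cos\sigma_j\,d\beta_j+\cos\tau_{j+1}\,d\beta_{j+1}.\tag{5.1}$$
For fixed $F$, it follows that $\partial\omega/\partial k_j$ has the sign of $\cos\sigma_j+\cos\tau_j$. This is also the sign of $\cot\sigma_j+\cot\tau_j$, which by the cotangent rule equals $\sin\beta_j\,L_j(k)$, where
$$L_j(k)=\frac{k_{j+1}+k_j\cos\alpha_j}{\sin\alpha_j}+\frac{k_{j-1}+k_j\cos\alpha_{j-1}}{\sin\alpha_{j-1}}.$$
The function $L_j$ is linear, and $L_j(1,\dots,1)>0$.

### 5.2. Critical roofs

Now let $F$ vary as well, and put $V=\operatorname{vol}W^+$.

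**Lemma 5.1.** *Suppose that $W^+$ is compact, that $\omega>\kappa S$, and that $dV,d\omega,dS$ are linearly dependent. Then $F$ is regular, and $W^+$ is a pyramid whose apex lies on the perpendicular through the center of $F$.*

*Proof.* If $d\omega$ were a multiple of $dS$, all the $L_j(k)$ would vanish. Then $\omega(uk)$ would be independent of $u$, giving $\omega=\kappa S$. Thus $dV$ is a combination of $dS$ and $d\omega$, say
$$2\kappa\,dV=\mu\sum d\alpha_j-\mu'\sum d\gamma_j.\tag{5.2}$$

Schläfli's formula [M] says that $2\kappa\,dV$ is the sum, over the edges, of the length times the differential of the dihedral angle. It holds for generic positions of the bounding planes. It therefore holds here by continuity, since $V$ is a $C^1$ function of the planes and an edge that disappears has length tending to zero.

Call an edge between nonconsecutive walls a *ridge*. The ridges correspond to noncrossing diagonals of an abstract $N$-gon with vertices $n_1,\dots,n_N$. Complete these diagonals to a triangulation. Any three of the $n_j$ are linearly independent, because three side lines of a convex polygon are never projectively concurrent. So the products $\langle n_i,n_j\rangle$ along the sides and diagonals of the triangulation can be varied independently.

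We can therefore change one ridge angle while fixing the other ridge angles and all $\alpha_j,\beta_j,\gamma_j$. By (5.2), that ridge would have length zero. Hence there are no ridges, and $W^+$ is a pyramid.

Let its apex be at distance $r_j$ from $p_j$ and at distance $H$ from the base plane. Then $\sin\eta_j=\operatorname{sn}H/\operatorname{sn}r_j$. The law of cosines in wall $j$ gives
$$\operatorname{sn}r_j\cos\sigma_j+\operatorname{sn}r_{j-1}\cos\tau_j=(\operatorname{cs}r_j+\operatorname{cs}r_{j-1})\operatorname{tn}(\ell_j/2).$$
Insert (5.1) in (5.2), and compare the coefficients of $d\gamma_j$ and $d\beta_j$ with Schläfli's. We find $\mu\ne0$ and, with $c=\operatorname{sn}H/\mu\neq0$,
$$\operatorname{sn}r_j=c(r_j+\mu'),\qquad(\operatorname{cs}r_j+\operatorname{cs}r_{j-1})\operatorname{tn}(\ell_j/2)=c\,\ell_j.$$
Put $\delta=|r_j-r_{j-1}|<\ell_j$. Subtracting two equations of the first kind gives
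$$(\operatorname{cs}r_j+\operatorname{cs}r_{j-1})\operatorname{tn}(\delta/2)=c\,\delta.$$
Since $\operatorname{tn}(x/2)/x$ is strictly monotone, $\delta=0$. So the $r_j$ are all equal, with $\operatorname{cs}r_j\ne0$, and then the $\ell_j$ are all equal. Thus $F$ is equilateral and inscribed in a circle whose axis contains the apex. ∎

### 5.3. Sections

A point at height $t$ above the point $x$ of the base plane is $\operatorname{cs}t\,x+\operatorname{sn}t\,n$. Put $u=\operatorname{tn}t$. The point belongs to $W^+$ exactly when $x$ belongs to
$$D_u=\{x:\ \langle x,n_j\rangle\ge uk_j\text{ for all }j\}.$$
This set is compact. Let $A(u)$ be its area, so that $V=\int A(\operatorname{tn}t)\operatorname{cs}^2t\,dt$. In hyperbolic space, $A$ is Lipschitz on $[0,1]$.

Side $j$ of $D_u$ lies at signed distance $d$ from a line, where $\operatorname{sn}d=uk_j$. It has geodesic curvature $\kappa\operatorname{tn}d$, and it moves inward with speed $\operatorname{tn}d/u$. Where sides $i$ and $j$ meet, the exterior angle $\theta_{ij}(u)$ satisfies
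$$\cos\theta_{ij}(u)=\frac{\langle n_i,n_j\rangle-\kappa u^2k_ik_j}{\sqrt{(1-\kappa u^2k_i^2)(1-\kappa u^2k_j^2)}}.\tag{5.3}$$
When every corner is a transverse crossing of two sides, Gauss–Bonnet gives
$$\kappa(A-uA')=2\pi\chi(D_u)-\sum_{\rm corners}\theta_{ij}(u).\tag{5.4}$$
The $t$-derivative of $A\operatorname{sn}t\operatorname{cs}t$ is $2A\operatorname{cs}^2t-(A-uA')$. So if $A$ vanishes from height $h$ on, then
$$2V=\int_0^h(A-uA')\,dt.\tag{5.5}$$

## 6. Case I of the pyramidal inequality: the sphere

For a random $\xi\in S^3$, the expected number of sign changes in the cyclic sequence $\langle \xi,w_j\rangle$ is $(2\pi-\omega)/\pi$. There are at least two changes unless $\xi$ or $-\xi$ lies in $W^+\cup W^-$. Since $\operatorname{vol}S^3=2\pi^2$,
$$\operatorname{vol}W^++\operatorname{vol}W^-\ge\pi\omega/2.$$
Recall that $\omega(Q)>S$ and $\operatorname{vol}Q<\pi S/4$. Hence
$$\omega\ge\omega(Q)\quad\Longrightarrow\quad\max(\operatorname{vol}W^+,\operatorname{vol}W^-)>\operatorname{vol}Q.\tag{6.1}$$

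Consider all roofs with at most $N$ sides, base area $S$, and both volumes $\operatorname{vol}W^\pm\ge\operatorname{vol}Q$. We allow a lune as a base with two sides. By (6.1), the roof of $Q$ belongs to this class.

The angle $\omega$ attains a maximum on the class. Indeed, take a maximizing sequence with a fixed number of walls whose normals converge. The volumes are continuous in the normals, so no limiting normal is $\pm n$. The bases therefore converge to a polygon or lune of area $S$. Keep one wall for each side of the limit, in cyclic order, and discard the others. This does not lower either volume. By the triangle inequality for the normals, it does not lower $\omega$.

We claim that for every maximizer, one of $W^\pm$ is a copy of $Q$. A maximizer has $\omega\ge\omega(Q)$. Let $Q'$ be the regular $N$-gonal pyramid with base area $S$ and solid angle $\omega$. Then $\operatorname{vol}Q'\le\operatorname{vol}Q$.

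**Digons.** Suppose that the base is a lune, of angle $\alpha=S/2$. Then $\omega=2\gamma$. After a reflection, we may assume that $\beta=(\beta_1+\beta_2)/2\le\pi/2$. The set $W^+$ is the suspension of a spherical triangle, and has volume $\frac\pi2(2\beta+\gamma-\pi)$. By (3.1),
$$\cos^2(\gamma/2)=\sin^2\beta-\sin\beta_1\sin\beta_2\sin^2(\alpha/2)\ge\sin^2\beta\cos^2(\alpha/2),$$
with equality when $\beta_1=\beta_2$. So $\operatorname{vol}W^+$ is at most the volume of the regular 2-gonal pyramid with the same $S$ and $\omega$. By Proposition 2.1 this is less than $\operatorname{vol}Q'$, a contradiction.

**Three or more sides.** By (6.1), we may assume that $\operatorname{vol}W^->\operatorname{vol}Q$. The differentials $dV,d\omega,dS$ are dependent, since otherwise we could raise $\omega$ while fixing $V$ and $S$. By Lemma 5.1, $W^+$ is a right pyramid on a regular base, of some height $h'\in(0,\pi)$. Then $W^-$ is a right pyramid of height $\pi-h'$. We have $h'\ne\pi/2$, because $\omega>S$.

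The lower of these two pyramids has solid angle $\omega$ and volume at least $\operatorname{vol}Q$. By Proposition 2.1, its volume is at most $\operatorname{vol}Q'\le\operatorname{vol}Q$. Equality holds throughout, so it is a copy of $Q$. This proves the claim, and shows that the maximum is $\omega(Q)$.

Now take a roof as in Theorem 3. Since $b\ge0$, (6.1) gives $\operatorname{vol}W^->\operatorname{vol}Q$. If $\operatorname{vol}W^+\ge\operatorname{vol}Q$, then the roof is a maximizer, and $W^+$ is a copy of $Q$. In every case $\operatorname{vol}W^+\le\operatorname{vol}Q<\operatorname{vol}W^-$, so $b>0$. ∎

## 7. Case II of the pyramidal inequality: hyperbolic space

Here the bases of a given area do not form a compact family, so we compare sections directly. We begin with an estimate that holds for every roof.

**Lemma 7.1.** *For all but finitely many $u\in(0,1)$ with $D_u\ne\emptyset$,*
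$$(A/u)'\ge\omega(uk)/u^2.$$

*Proof.* Exclude the levels of the vertices of $W^+$, and the levels tangent to its edges. The part of $W^+$ up to level $u$ is a convex body. Its boundary consists of $F$, of $N$ lateral faces, and of a copy of $D_u$.

Let $G$ be the graph of edges between lateral faces. Its leaves are the points $p_j$ and the corners of $D_u$. It has no cycle, since a cycle would separate some lateral face from $F$.

Every tree of $G$ contains a corner. Otherwise, take a leaf $p_j$ of that tree and follow the boundary of face $j+1$ along the tree. We arrive at $p_{j+1}$ without meeting $D_u$. Repeating this, we find that no lateral face meets $D_u$, which is impossible.

Let $m(T)\ge1$ be the number of corners in the tree $T$. The boundary of $D_u$ has as many arcs as corners. Euler's formula for the boundary of the body therefore gives
$$\chi(D_u)=1+\sum_T(m(T)-1).$$

If $m(T)\ge2$, the angles at the corners of $T$ add up to at most $\pi m(T)\le2\pi(m(T)-1)$.

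Suppose that $m(T)=1$. By (5.3), $\theta_{ij}(u)$ is the angle between $n_i-uk_in$ and $n_j-uk_jn$. Take a branch point of $T$, at level $u'<u$ above $x$. For the walls through it, these vectors are orthogonal to the timelike vector $x+(u'/u)n$. So they lie in a Euclidean space, and their angles obey the triangle inequality. Descending the tree, we find that the angle at its corner is at most the sum of the $\theta_{j,j+1}(u)$ over its leaves $p_j$.

Finally, $\sum_j\theta_{j,j+1}(u)=2\pi-\omega(uk)$. Thus (5.4) gives $A-uA'\le-\omega(uk)$, as required. ∎

Now take a roof as in Theorem 3.

### 7.1. The bias is positive

We show that $b=0$ implies $\omega\le0$. We use Reshetnyak's theorem [R]: a closed rectifiable curve in $H^2$ is the image of the boundary of a convex Euclidean region, under a 1-Lipschitz map of the region that preserves arc length on the boundary. Applied to $\partial F$, it gives a convex Euclidean polygon with sides $\ell_j$ and angles $\alpha_j^*\in[\alpha_j,\pi]$.

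Erect Euclidean walls on this polygon at the angles $\beta_j$, with unit normals $w_j^*$. If $b=0$, then $\sum(\ell_j/\sin\beta_j)w_j^*=0$. So the closed spherical polygon through the $w_j^*$ lies in no open hemisphere, and it has length at least $2\pi$ [Fe]. By (3.1), its sides are at most $\pi-\gamma_j$. Hence $\omega\le0$.

Our roof has $\omega\ge\omega(Q)>0$, so it has $b>0$.

### 7.2. A modification

Maximize $\omega(k')$ over the compact set where $k'_j\le k_j$ for all $j$ and $b(k')\ge0$. At the maximum, $b>0$ by Section 7.1. We are then free to lower any $k_j'$, so $L_j(k')\ge0$. The passage from $k$ to $k'$ enlarges $W^+$ and does not lower $\omega$. In proving the inequality, we may therefore assume that
$$L_j(k)\ge0\quad\text{for all }j.$$
Since $\omega(0)=-S<0$, the function $\omega(uk)$ has a largest zero $u_*$ in $(0,1)$.

### 7.3. The roof closes by level $u_*$

For $c\ge0$, put $k^c=k+(c,\dots,c)$. All the $L_j(uk^c)$ are nonnegative. So $\omega(uk^c)\ge\omega(uk)>0$ for $u_*<u<1$. By Lemma 7.1, $A(u)/u$ is nondecreasing on $(u_*,1)$ for each of the roofs $(F,k^c)$.

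Suppose that our roof has $A(u_0)>0$, where $u_*<u_0<u_1<1$. Let $c>0$ be largest with $D_{u_0}(k^c)\ne\emptyset$. For $0\le c'<c$, the set $D_{u_0}(k^{c'})$ has positive area, and hence so does $D_{u_1}(k^{c'})$. By compactness, $D_{u_1}(k^c)\neq\emptyset$.

Join a point of $W^+(k^c)$ at level $u_1$ to an interior point of $F$. The segment crosses level $u_0$ strictly inside all the walls. This contradicts the choice of $c$.

So $A=0$ from $u_*$ on. Being convex, $W^+$ has no points above that level, and it is compact.

### 7.4. Comparison with a pyramid

Let stars denote the angles of the roof $(F,u_*k)$. Since $\sum(\pi-\gamma_j^*)=2\pi$, there is a cycle of unit vectors $e_j\in\mathbb R^2$ turning successively through the angles $\pi-\gamma_j^*$. Consider the lines $\zeta\cdot e_j=\cos\beta_j^*$. Line $j$ meets line $j+1$ at signed distance
$$\frac{\cos\beta_{j+1}^*+\cos\beta_j^*\cos\gamma_j^*}{\sin\gamma_j^*}=\sin\beta_j^*\cos\sigma_j^*$$
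from the foot of its perpendicular from the origin. This intersection lies in the open unit disk. The side on line $j$ has signed length $\sin\beta_j^*(\cos\sigma_j^*+\cos\tau_j^*)$, which is nonnegative because $L_j\ge0$. So the lines bound a convex polygon $F'$ in the disk.

Read the disk as the Klein model, with origin $o$. The inward unit normals $n_j'=-(e_j,\cos\beta_j^*)/\sin\beta_j^*$ satisfy
$$\langle n_j',n_{j+1}'\rangle=-\cos\alpha_j,\qquad\langle o,n_j'\rangle=u_*k_j.$$
Thus $F'$ has the angles of $F$. In particular, it is nondegenerate and has area $S$. The walls of $(F',k)$ all pass through the point at level $u_*$ above $o$. They bound a pyramid $Y$ of solid angle $\omega(k)$. (A side of length zero gives a wall that supports $Y$ along a lateral edge. The exterior angles on its two sides then add, here and in (5.3).)

Height increases along each lateral edge of $Y$. So for $u<u_*$, the section of $Y$ is a disk with one corner on each such edge. By (5.4), its area satisfies
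$$(A_Y/u)'=\omega(uk)/u^2.$$
By Lemma 7.1, $(A-A_Y)/u$ is nondecreasing up to the top level of $W^+$. There $A=0$, so the quotient is nonpositive. Hence $A\le A_Y$ throughout, and
$$\operatorname{vol}W^+\le\operatorname{vol}Y.$$

### 7.5. Rearranging the base

We show that $Y$ has at most the volume of the regular $N$-gonal pyramid with the same base area and solid angle. That volume is at most $\operatorname{vol}Q$.

Let $h$ be the height of $Y$, and let $r$ be the distance from its apex. Then
$$\omega(Y)=\int_{F'}\frac{\sinh h}{\sinh^3r}\,dA,\qquad \operatorname{vol}Y=\int_{F'}\frac{\sinh h}{\sinh^3r}\Big(\int_0^r\sinh^2s\,ds\Big)dA.$$
Both integrands decrease with $r$, hence with the distance from $o$. For the second, note that the ratio of the derivatives of $\int_0^r\sinh^2$ and $\sinh^3r$ is $1/(3\cosh r)$, which decreases.

Moving $o$ to the nearest point of $F'$ lowers neither integral. By continuity, we may thus assume that $o$ is interior to $F'$. Cut $F'$ into at most $N$ triangles with apex $o$.

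Consider one of them, with angle $a$ at $o$. In polar coordinates, its far side is $\tanh\rho=\delta\sec\theta$, with $\theta$ in an interval of length $a$. Let $\psi(s)$, $0\le s\le a$, be the increasing rearrangement of $|\theta|$. Then $\psi\ge s/2$ and $\psi'\ge1/2$. So $\sec\psi(s)/\sec(s/2)$ is nondecreasing.

The isosceles triangle with the same angle and area has the rearranged profile $\tanh\rho=\delta_0\sec(s/2)$. The two increasing profiles therefore cross once, and passing to the isosceles triangle moves area from outside a circle about $o$ to inside it. This lowers neither integral.

We now have at most $N$ wedges of height $h$. Their total opening is $2\pi$, their total area is $S$, and their total solid angle is at least $\omega(Y)$. Proposition 2.1, with $n=N$ and $j=0$, gives the assertion. Hence $\operatorname{vol}W^+\le\operatorname{vol}Q$.

### 7.6. Equality

Return to the unmodified roof, and suppose that $\operatorname{vol}W^+=\operatorname{vol}Q$. We know that $W^+$ is compact and $b>0$. If $dV,d\omega,dS$ were independent, we could raise $V$ while fixing $\omega$ and $S$, contrary to the inequality just proved. So by Lemma 5.1, $W^+$ is a regular pyramid. It has the base and the volume of $Q$, so it is a copy of $Q$. ∎

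## Appendix 1. A proof of Proposition 2.1

Put $\phi(x)=1/\sin^2(x/2)$, a decreasing function on $(0,\pi]$. For $0<q<1$, define
$$M_q(x,y)=\phi^{-1}\big((1-q)\phi(x)+q\phi(y)\big).$$
This extends continuously to $[0,\pi]^2$, with $M_q(x,x)=x$.

**Lemma A.1.** *The function $M_q$ is concave. Its Hessian is negative definite at interior points with $x\ne y$.*

*Proof.* We have $\phi'^2=\phi^2(\phi-1)$ and $\phi''=\phi(3\phi-2)/2$. So $\phi'^2/\phi''=g(\phi)$, where
$$g(s)=\frac{2s}3-\frac29-\frac4{9(3s-2)}$$
is strictly concave for $s\ge1$.

Write $E$ for the average over the two arguments, with weights $1-q$ and $q$. The second derivative of $M=M_q$ in a direction $\xi\ne0$ satisfies
$$\phi'(M)M''=E(\phi''\xi^2)-\frac{(E\,\phi'\xi)^2}{g(E\phi)}.$$
By Cauchy–Schwarz, $(E\,\phi'\xi)^2\le E(\phi''\xi^2)\,Eg(\phi)$. Also $Eg(\phi)\le g(E\phi)$, strictly if $x\ne y$. The lemma follows, since $\phi'<0$. ∎

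Consider a wedge of opening $a$ and height $h$. Write $(\pi-x)/2$ for the base angles of its isosceles triangle, and $(\pi-y)/2$ for the dihedral angles along its two slanted edges. Its area is $\kappa(a-x)$, and its solid angle is $a-y$.

Two of its walls are vertical. The third has $k=\operatorname{sn}d/\operatorname{tn}h$, where $d$ is the altitude of the triangle from $o$. Right-triangle trigonometry and (3.1) give
$$\phi(a)=\operatorname{cs}^2d\;\phi(x),\qquad\phi(y)=(1+k^2)\phi(x).\tag{A.1}$$
By (5.3), the section at height $t$ has exterior angles $\pi-a$, $(\pi+z_t)/2$ and $(\pi+z_t)/2$, where
$$\phi(z_t)=\phi(x)-\kappa\operatorname{tn}^2t\,\big(\phi(y)-\phi(x)\big).\tag{A.2}$$
The angle $z_t$ runs monotonically from $z_0=x$ to $z_h=a$. By (5.4) and (5.5), the volume of the wedge is
$$\frac12\int_0^h\kappa(a-z_t)\,dt,\tag{A.3}$$
and the integrand is nonnegative. Equation (A.2) can be written as
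$$z_t=M_{\tanh^2t}(x,y)\quad(\kappa=-1),\qquad x=M_{\sin^2t}(z_t,y)\quad(\kappa=1).\tag{A.4}$$

Now let $h$ be the common height of the $Z_i$. Let $h_Z,x,y,z_t$ belong to $Z$. Fix $0<t\le h$, and list the triples $(x_i,y_i,z_{i,t})$ of the $Z_i$. Add $j$ triples $(\pi,\pi,\pi)$ and $n-m-j$ triples $(0,0,0)$. All $n$ triples satisfy (A.4).

By hypothesis, their average is $(x,y,\bar z_t)$, where $\bar z_h=a$. In either geometry, Lemma A.1 and Jensen's inequality give
$$\kappa\,\phi(\bar z_t)\le\kappa\,\phi(x)-\operatorname{tn}^2t\,\big(\phi(y)-\phi(x)\big).$$
At $t=h$, comparison with (A.2) at $t=h_Z$ shows that $h\le h_Z$. For $t\le h$, the same inequality then says that $\kappa\bar z_t\ge\kappa z_t$. By (A.3),
$$\sum\operatorname{vol}Z_i=\frac n2\int_0^h\kappa(a-\bar z_t)\,dt\le\frac n2\int_0^{h_Z}\kappa(a-z_t)\,dt=n\operatorname{vol}Z.$$

If equality holds, then Jensen's inequality is an equality for $0<t<h$. The average argument of $M_q$ in (A.4) is an interior point off the diagonal. By Lemma A.1, all $n$ triples coincide. So no triples were added, and every $Z_i$ has the same $a$, $x$ and $y$ as $Z$. ∎
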